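# A Kazhdan–Lusztig formula for all highest weights of a symmetrizable Kac–Moody algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the character of every irreducible highest weight module over every symmetrizable Kac–Moody algebra. The highest weight is arbitrary, and may lie on any number of Kac–Kazhdan hyperplanes of imaginary roots. The answer is a finite recursion of Kazhdan–Lusztig type, whose only inputs are the weight, the Cartan matrix and the root multiplicities. The same polynomials give the radical layers of Verma modules and the $\mathfrak n$-cohomology of simple modules.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$ be a complex symmetrizable Kac–Moody algebra, with simple roots $\alpha_i$, coroots $h_i$, root lattice $Q\supset Q_+$ and standard form $(\,,)$. Write $w\circ\lambda=w(\lambda+\rho)-\rho$. Let $M(\lambda)$, $M^*(\lambda)$, $L(\lambda)$ be the Verma, dual Verma and simple modules. Ext groups are taken in weight modules, so $\operatorname{Ext}^k(M(\mu),X)=H^k(\mathfrak n,X)_\mu$. Put
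$$c_\lambda(\beta)=2(\lambda+\rho,\beta)-(\beta,\beta),\qquad m(\beta)=\sum_{n\ge1}\dim\mathfrak g_{\beta/n}.$$

### Previous results

Kashiwara and Tanisaki [KT1] express $\operatorname{ch}L(w\circ\lambda)$, for $w$ in the integral Weyl group $W(\lambda)$, through the Kazhdan–Lusztig polynomials of $W(\lambda)$. They assume:

1. $\lambda$ is *non-critical*: $c_\lambda(\alpha)\ne0$ for all positive imaginary roots $\alpha$;
2. $(\lambda+\rho,\alpha^\vee)\notin\mathbb Z_{\le0}$ for all positive real roots $\alpha$;
3. $\lambda$ has trivial stabilizer;
4. $\lambda$ is rational.

They later treated all non-critical weights in affine type [KT2]. For general $\mathfrak g$, the strongest results I know combine Fiebig [Fi] with Elias–Williamson [EW]. These remove rationality, but concern non-critical blocks with a dominant or antidominant weight.

Critical weights have been studied mainly in affine type, where Feigin and Frenkel conjectured a formula in periodic polynomials. See [FG] for regular integral weights, and [AF] for subgeneric blocks and antidominant subquotients. I understand that Dhillon and Yang have announced a proof of that conjecture. I have not seen it, and claim no priority in affine type.

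For critical weights in indefinite type, Kac and Kazhdan [KK] determine which simple modules occur in $M(\lambda)$. I know of no general formula, even a conjectural one, for their multiplicities. Special families over Borcherds algebras are studied in [N, PST].

### The new result

We remove all four hypotheses.

Write $\mu\preceq\lambda$ if $\lambda-\mu\in Q_+$ and $c_\lambda(\lambda-\mu)=0$. This partial order has finite intervals. Call $\beta\in Q_+\setminus\{0\}$ *fundamental* if its support is connected and $(\beta,\alpha_i)\le0$ for all $i$. Then either $(\beta,\beta)<0$, or the support is affine and $\beta$ is a multiple of its null root $\delta$ [K, Chs. 4–5]. A bar denotes $v\mapsto v^{-1}$.

**Theorem A.** *There is a unique matrix $R=(R_{\lambda\mu})_{\lambda,\mu\in\mathfrak h^*}$ over $\mathbb Z[v^{\pm1}]$ with the following properties, where $\beta=\lambda-\mu$.*

**(R1)** *$R_{\lambda\lambda}=1$, $R_{\lambda\mu}=0$ unless $\mu\preceq\lambda$, and $R\bar R=1$.*

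**(R2)** *If $\mu\prec\lambda$, then $R'_{\lambda\mu}(1)=2m(\beta)$.*

**(R3)** *Let $\beta\in Q$ and $(\beta,\alpha_i)>0$. Put $s=s_i$, $a=\langle\lambda+\rho,h_i\rangle$, $b=\langle\mu+\rho,h_i\rangle$. Then*
$$R_{\lambda\mu}=\begin{cases}R_{s\circ\lambda,s\circ\mu}+(v-v^{-1})R_{\lambda,s\circ\mu}&\text{if }a,b\in\mathbb Z,\ a>0>b,\\ vR_{s\circ\lambda,s\circ\mu}&\text{if }a=0\text{ or }b=0,\\ R_{s\circ\lambda,s\circ\mu}&\text{otherwise.}\end{cases}$$

**(R4)** *If $\beta=\beta_1+\beta_2$, where $\beta_1,\beta_2\in Q_+$ have mutually orthogonal supports, then $R_{\lambda\mu}=R_{\lambda,\lambda-\beta_1}R_{\lambda,\lambda-\beta_2}$.*

**(R5)** *Let $\mu\prec\lambda$ with $\beta$ fundamental. If $(\beta,\beta)<0$, then $R_{\lambda\mu}\in v^{-1}\mathbb Z[v]$. If $\beta\in\mathbb N\delta$, then the integers $a_{k,j}$ defined by*
$$\sum_{n\ge0}R_{\lambda,\lambda-n\delta}\,z^n=\prod_{k\ge1}\prod_{j\in\mathbb Z}(1-v^jz^k)^{-a_{k,j}}$$
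*vanish for $j<-1$.*

Let $L(\lambda)=\operatorname{soc}_0\subset\operatorname{soc}_1\subset\cdots$ be the socle filtration of $M^*(\lambda)$, and let $\operatorname{rad}^jM(\lambda)=\operatorname{soc}_{j-1}^\perp$.

**Theorem B.** *There is a unique matrix $P$, unitriangular for $\preceq$, with $P=R\bar P$ and $P_{\lambda\mu}\in v\mathbb Z[v]$ for $\mu\ne\lambda$. Put $K=P^{-1}$. For all $\lambda,\mu\in\mathfrak h^*$,*
$$P_{\lambda\mu}=\sum_j[\operatorname{rad}^jM(\lambda)/\operatorname{rad}^{j+1}M(\lambda):L(\mu)]\,v^j,\qquad K_{\lambda\mu}=\sum_k\dim H^k(\mathfrak n,L(\lambda))_\mu\,(-v)^k.\tag{1}$$
*In particular,*
$$[M(\lambda):L(\mu)]=P_{\lambda\mu}(1),\qquad \operatorname{ch}L(\lambda)=\sum_{\mu\preceq\lambda}K_{\lambda\mu}(1)\operatorname{ch}M(\mu).$$

Section 8 recovers the theorem of [KT1]. At the affine critical level, I do not rewrite the answer in terms of periodic polynomials.

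**Example.** Take the Cartan matrix $\begin{pmatrix}2&-3\\-3&2\end{pmatrix}$ and $\langle\lambda,h_1\rangle=1$, $\langle\lambda,h_2\rangle=-5$. Let $\mu=\lambda-2\alpha_1-2\alpha_2$. The only weight strictly between them for $\prec$ is $\nu=\lambda-2\alpha_1$, and $m(\lambda-\mu)=2$. The rules give
$$R_{\lambda\nu}=R_{\nu\mu}=v-v^{-1},\qquad R_{\lambda\mu}=(v-v^{-1})(1+v),\qquad P_{\lambda\mu}=v+v^2.$$
Hence $\dim L(\lambda)_\mu=4$, which a direct computation confirms. Both parities occur in $P_{\lambda\mu}$. This never happens for a Coxeter group.

### Method

We replace the flag manifold by configuration spaces, following Schechtman–Varchenko, Bezrukavnikov–Finkelberg–Schechtman [BFS] and Kapranov–Schechtman. The weight arguments of §4 are in the style of [BGS], and §5 adapts Vogan's argument [V]. Reflection relations for sheaves on these spaces were also obtained, by another method, in [SW].

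The main new step is the vanishing theorem of §6. It supplies the initial values that reflections cannot reach.

## 2. The recursion

We prove uniqueness in Theorem A by computing $R_{\lambda\mu}$, for $\mu\prec\lambda$, by induction on the height of $\beta$.

If some $(\beta,\alpha_i)>0$, then (R3) involves only smaller heights. If the support of $\beta$ is disconnected, use (R4).

Otherwise $\beta$ is fundamental. Put $D=0$ if $(\beta,\beta)<0$. If $\beta=n\delta$, let $D$ be the coefficient of $z^n$ in the product in (R5) restricted to $k<n$, which is already known. Then $X=R_{\lambda\mu}-D$ lies in $v^{-1}\mathbb Z[v]$, and
$$X+\bar X=-D-\bar D-\sum_{\mu\prec\nu\prec\lambda}R_{\lambda\nu}\bar R_{\nu\mu},\qquad X'(1)=2m(\beta)-D'(1).$$
The first equation determines $X$ up to a multiple of $v-v^{-1}$, and the second determines the multiple.

Likewise, $P_{\lambda\mu}$ must be the part of positive degree of $\sum_{\mu\preceq\nu\prec\lambda}R_{\lambda\nu}\bar P_{\nu\mu}$.

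**From now on, define $P$ and $K$ by (1), and put $R=P\bar K$.** Both theorems follow once we prove $PK=1$ and (R1)–(R5).

The Casimir operator shows that $P$ and $K$ are unitriangular for $\preceq$. So $PK=1$ implies (R1) and $P=R\bar P$. The entry $K_{\lambda,\lambda-\beta}$ can be computed in the Levi subalgebra on the support of $\beta$. By the Künneth formula, $PK=1$ therefore also implies (R4).

## 3. Localization on configuration spaces

Fix $\lambda\in\mathfrak h^*$ and $\beta\in Q_+$, and put $\Sigma=\{\lambda-\gamma:0\le\gamma\le\beta\}$. Consider the modules with finite-dimensional weight spaces and weights in $\lambda-Q_+$. Let $\mathcal C$ be the quotient of this category by the modules with no weight in $\Sigma$.

For $\nu\in\Sigma$, the functor $X\mapsto X_\nu$ is represented by a projective with a finite Verma flag. Thus $\mathcal C=A\text{-mod}$ for a finite-dimensional algebra $A$ with idempotents $1_\nu$. As a vector space,
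$$A=\bigoplus_{\kappa,\nu,\nu'\in\Sigma}U(\mathfrak n^-)_{\nu'-\kappa}\otimes U(\mathfrak n)_{\kappa-\nu}.$$
As usual, $\mathcal C$ is a highest weight category and $\operatorname{Ext}^k_{\mathcal C}(M(\nu),X)=H^k(\mathfrak n,X)_\nu$.

### 3.1. Passing to a root of unity

Let $\Xi\subset\mathbb C$ be the subgroup generated by the numbers $(\alpha_i,\alpha_j)/2$ and $(\lambda,\alpha_i)$. Write a character of $\Xi$ as $x\mapsto q^x$. Let $U$ be the Nichols algebra with braiding $q^{(\alpha_i,\alpha_j)}$, that is, the free algebra modulo the radical of its Hopf pairing. Its graded Yetter–Drinfeld modules with weights in $\lambda-Q_+$ form the quantum category $\mathcal O$. Truncating as above gives an algebra $A_q$.

**Lemma 3.1.** *There is a character $q$ of finite order such that $A_q\cong A$ compatibly with the $1_\nu$, and such that, for $0\le\gamma\le\beta$, we have $q^{c_\lambda(\gamma)}=1$ only if $c_\lambda(\gamma)=0$.*

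*Proof.* Over a dense open subset of the torus $\operatorname{Hom}(\Xi,\mathbb C^\times)$, the spaces $U_\gamma$ with $\gamma\le\beta$ form vector bundles. There the $A_q$ form an algebraic family.

The series $e^{\hbar x/2}$, $x\in\Xi$, are linearly independent. So $q^x=e^{\hbar x/2}$ is a $\mathbb C((\hbar))$-point over the generic point of the torus. By [EK, Theorem 4.2], the classical and quantum categories $\mathcal O$ over $\mathbb C[[\hbar]]$ are equivalent by a functor preserving the underlying $\mathfrak h$-graded modules. Hence $A_q\cong A\otimes\mathbb C((\hbar))$ at this point, compatibly with idempotents.

By Chevalley's theorem, such an isomorphism exists for all $q$ in a dense open set. The second condition is also open and dense. Finally, torsion points are Zariski dense. ∎

Fix such a $q$. The isomorphism matches Verma, dual Verma and simple modules, since these are defined in terms of the idempotents.

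### 3.2. The functor

Let $\mathbb A^\gamma$ be the space of coloured divisors $\sum\gamma_p\,p$ on $\mathbb C$ of total degree $\gamma$. We use the following result, for any finite set of colours and the braiding $q^{(\gamma,\gamma')}$.

**Theorem (Kapranov–Schechtman).** *A connected braided bialgebra $B=\bigoplus B_\gamma$ with finite-dimensional components functorially determines perverse sheaves $\mathcal F_\gamma(B)$ on $\mathbb A^\gamma$, constructible for the stratification by multiplicities. They have these properties.*

- *Under an equivalence of abelian categories, $\mathcal F_\gamma(B)$ corresponds to a diagram of the spaces $B_{\gamma_1}\otimes\cdots\otimes B_{\gamma_r}$ with $\sum\gamma_j=\gamma$.*
- *At $\sum\gamma_p\,p$, the stalk is $\bigotimes_p\operatorname{Tor}^B_{-\bullet}(\mathbb C,\mathbb C)_{\gamma_p}$ and the costalk is $\bigotimes_p\operatorname{Cotor}_B^\bullet(\mathbb C,\mathbb C)_{\gamma_p}$. Monodromy is given by the braiding, with Koszul signs.*

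The coloured sheaves and the equivalence, with "Janus sheaves", are constructed in [KS2]. Factorization, the stalk formula and Verdier duality are [KS1, Theorem 3.3.1]. They are stated there after direct image along the finite map forgetting colours. In either setting they are read off from the same Cousin complex.

For $\nu\in\Sigma$, let $j_\nu:S_\nu\hookrightarrow\mathbb A^\beta$ be the locus where the multiplicity at $0$ is exactly $\lambda-\nu$. On the open part $S_\nu^\circ$ where the other points are distinct, take the rank one local system with monodromy

- $q^{-2(\nu,\alpha_i)}$ when a point of colour $i$ circles $0$;
- $q^{2(\alpha_i,\alpha_j)}$ when it circles a point of colour $j$;
- $-q^{(\alpha_i,\alpha_i)}$ for a half-twist of two points of colour $i$.

Let $\mathcal I_\nu$ be its intersection complex on $S_\nu$. Put
$$\Delta_\nu=j_{\nu!}\mathcal I_\nu,\qquad\nabla_\nu=j_{\nu*}\mathcal I_\nu,\qquad\mathcal L_\nu=j_{\nu!*}\mathcal I_\nu.$$

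**Proposition 3.2.** *There is an exact functor $F:\mathcal C\to\operatorname{Perv}(\mathbb A^\beta)$ sending $M(\nu),M^*(\nu),L(\nu)$ to $\Delta_\nu,\nabla_\nu,\mathcal L_\nu$.*

*Proof.* By Lemma 3.1 we may work with Yetter–Drinfeld modules $X$ over $U$. Add a colour $\alpha_\infty$ with $(\alpha_\infty,\alpha_i)=-(\lambda,\alpha_i)$ and $(\alpha_\infty,\alpha_\infty)=0$. Give $X_{\lambda-\gamma}$ the degree $\alpha_\infty+\gamma$, and form the Radford biproduct $B=T(X)\#U$.

Define $FX$ by restricting $\mathcal F_{\alpha_\infty+\beta}(B)[-1]$ to the locus where the new point is at $0$. It is perverse by translation invariance. Each tensor product in its diagram is linear in $X$. So $F$ is exact and factors through $\mathcal C$.

The part of $B$ linear in $X$ is $X\otimes U$. The bar and cobar complexes show that the point $0$ contributes $\operatorname{Tor}^U_{-\bullet}(\mathbb C,X)$ to stalks and $\operatorname{Cotor}_U^\bullet(\mathbb C,X)$ to costalks. Now $M(\nu)$ is free of rank one over $U$, and $M^*(\nu)$ is cofree of rank one. Hence $FM(\nu)$ has zero stalks outside $S_\nu$, and $FM^*(\nu)$ has zero costalks outside $S_\nu$. On $S_\nu^\circ$, both are the stated local system.

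A Nichols algebra has no indecomposables or primitives of height at least $2$. So its Tor and Cotor in such degrees vanish in homological degrees $\le1$. These are the strict support and cosupport conditions, and both sheaves restrict to $\mathcal I_\nu$ on $S_\nu$.

The kernel and cokernel of $M(\nu)\to M^*(\nu)$ have weights below $\nu$, so their sheaves vanish on $S_\nu$. By exactness, $FL(\nu)=\mathcal L_\nu$. ∎

## 4. Weights

Our local systems have finite monodromy. So the sheaves above underlie mixed Hodge modules [Sa], with coefficients in a cyclotomic field that we extend to $\mathbb C$. Shift the numbering of weights so that each $\mathcal I_\nu$ has weight $0$.

Choose a point $i_\nu:\{p\}\hookrightarrow S_\nu^\circ\subset\mathbb A^\beta$, and put
$$\omega_\nu\mathcal G=R\operatorname{Hom}(i_\nu^!\Delta_\nu,i_\nu^!\mathcal G).$$
This is the costalk, normalized so that $\omega_\nu\Delta_\nu=\mathbb C$.

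**Lemma 4.1.** *The complexes $i_\nu^*\mathcal L_x$ and $i_\nu^!\mathcal L_x$ are pure of weight $0$. Thus $H^k\omega_\nu\mathcal L_x$ is pure of weight $k$.*

*Proof.* We may assume $\nu\le x$. Addition of divisors is étale at $(0,p)$. In these coordinates, $\mathcal L_x$ is the product of a smooth rank one factor and a pure intersection complex $\mathcal G$ on $\mathbb A^{x-\nu}$ whose stratification is invariant under dilation.

By contraction, the stalk of $\mathcal G$ at $0$ equals $R\Gamma(\mathcal G)$. It therefore has weights both $\le0$ and $\ge0$. The costalk is treated dually. ∎

**Lemma 4.2.** *For $X\in\mathcal C$, consider*
$$\operatorname{Ext}^k(M(\nu),X)\xrightarrow{F}\operatorname{Hom}(\Delta_\nu,FX[k])\xrightarrow{\epsilon}H^k\omega_\nu FX.$$

(a) *The composite is bijective.*

(b) *For $k=0$, $\epsilon$ is bijective. For $k=1$, its kernel is spanned by the composites of maps $\Delta_\nu\to\Delta_\nu[1]$ with $F(\phi)[1]$, for $\phi\in\operatorname{Hom}(M(\nu),X)$.*

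(c) *$F$ identifies the lattices of subobjects of $X$ and $FX$.*

*Proof.* (a) The composite is a morphism of cohomological functors. It is bijective on the $M^*(x)$, which generate the derived category.

(b) By (a), the kernels $Z^k(X)$ of $\epsilon$ form a cohomological functor, zero for $k<0$. So $Z^0$ is left exact. It vanishes on all $M^*(x)$, hence on simples, hence identically. Thus $Z^1$ is left exact.

The natural map
$$\operatorname{Hom}(M(\nu),X)\otimes\operatorname{Hom}(\Delta_\nu,\Delta_\nu[1])\to Z^1(X)$$
is bijective for $X=M^*(x)$, by adjunction. Its source is exact on objects with a dual Verma flag. So the map is bijective on those objects, and in particular on injectives. By left exactness it is always bijective.

(c) A simple subobject of $FX$ is the image of a map from some $\Delta_\nu$. By (b), it comes from a submodule of $X$. Now induct on length. ∎

We identify $\operatorname{Ext}^k(M(\nu),X)$ with $H^k\omega_\nu FX$.

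**Proposition 4.3.**

(a) *$W_j\nabla_x=F(\operatorname{soc}_jM^*(x))$ and $W_{-j}\Delta_x=F(\operatorname{rad}^jM(x))$.*

(b) *$PK=1$.*

(c) *The map $\operatorname{Ext}^k(L(\nu),L(x))\to\operatorname{Ext}^k(M(\nu),L(x))$ is surjective for all $k,\nu,x$.*

(d) *$W_{k-j}\operatorname{Ext}^k(M(\nu),M(x))$ is the image of $\operatorname{Ext}^k(M(\nu),\operatorname{rad}^jM(x))$. In particular, the weights are $\le k$, and the weight filtration is independent of all choices. Moreover,*
$$R_{x\nu}=\sum_{k,w}(-1)^k\dim\operatorname{gr}^W_w\operatorname{Ext}^k(M(\nu),M(x))\,v^{-w}.\tag{2}$$

*Proof.* Use Lemma 4.2(c) to regard the $W_j=W_j\nabla_x$ as subobjects of $M^*=M^*(x)$. Then $W_0=L(x)$, and the layers are semisimple. For $\nu\ne x$ we have $\operatorname{Ext}^\bullet(M(\nu),M^*)=0$, so
$$\operatorname{Ext}^{k-1}(M(\nu),M^*/W_j)\cong\operatorname{Ext}^k(M(\nu),W_j).$$
By Lemma 4.1, the right side has weights $\le k+j$, whereas $\operatorname{Ext}^{k-1}(M(\nu),M^*/W_{j+1})$ has weights $>k+j$. Hence
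$$\operatorname{Ext}^{k-1}(M(\nu),W_{j+1}/W_j)\to\operatorname{Ext}^{k-1}(M(\nu),M^*/W_j)\quad\text{is surjective.}\tag{3}$$

(a) For $k=1$, (3) says that $W_{j+1}/W_j$ is the submodule generated by all singular vectors of $M^*/W_j$. This description commutes with truncation. A highest weight module that is simple in all large truncations is simple. So the description gives the socle filtration of the untruncated module. The dual argument, with $i_\nu^*$ and $\operatorname{Ext}(-,M^*(\nu))$, handles $\Delta_x$.

(b) Compute the weighted Euler characteristic of $\omega_\nu\nabla_x$ from the layers of $\nabla_x$. This gives $\sum_yP_{xy}K_{y\nu}=\delta_{x\nu}$.

(c) By (3) with $j=0$, the connecting map
$$\operatorname{Ext}^{k-1}(M(\nu),\operatorname{soc}_1/\operatorname{soc}_0)\to\operatorname{Ext}^k(M(\nu),L(x))$$
is onto for $k\ge1$. (For $\nu=x$ its target is zero.) Since $\operatorname{soc}_1/\operatorname{soc}_0$ is semisimple, (c) follows by induction from the trivial case $k=0$.

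(d) The group $\operatorname{Ext}^k(M(\nu),\operatorname{rad}^j)$ has weights $\le k-j$, while $\operatorname{Ext}^k(M(\nu),M(x)/\operatorname{rad}^j)$ has weights $>k-j$. This gives the description of $W$. By additivity, the right side of (2) is $\sum_yP_{xy}\bar K_{y\nu}$. ∎

As noted in §2, this proves (R1) and (R4).

## 5. Reflections: proof of (R3)

Fix $i$. Write $s\nu=s_i\circ\nu$ and $a_\nu=\langle\nu+\rho,h_i\rangle$. Let $\mathfrak l=\mathfrak h+\mathbb Ce_i+\mathbb Cf_i$, and let $\mathfrak u$ be the nilradical of $\mathfrak l+\mathfrak n$.

### 5.1. The non-integral case

For $a\notin\mathbb Z$, let $\mathbb M^a$ be the category of weight modules on which $e_i$ is locally nilpotent and $h_i$ has eigenvalues in $a+\mathbb Z$. Over $\mathfrak l$, every such module is a direct sum of simple Verma modules.

In [KT1, §2.4], twisted localization at $f_i$ gives functors $T(a):\mathbb M^a\to\mathbb M^{-a}$ with $T(a)M(\nu)=M(s\nu)$. It also gives a morphism $\mathrm{id}\to T(-a)T(a)$ that is invertible on Verma modules. These constructions commute with direct sums and with restriction to $\mathfrak l$. Applying the last statement to $\mathfrak l$ shows that the morphism is always invertible. Hence $T(a)$ is an equivalence, and $T(a)L(\nu)=L(s\nu)$.

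The resolution $U(\mathfrak g)\otimes_{U(\mathfrak l)}(\Lambda^\bullet\mathfrak u\otimes M_{\mathfrak l}(\nu))$ of $M(\nu)$ is projective in $\mathbb M^a$. So
$$\operatorname{Ext}^k_{\mathbb M^a}(M(\nu),X)=\operatorname{Hom}_{\mathfrak l}(M_{\mathfrak l}(\nu),H^k(\mathfrak u,X))=H^k(\mathfrak n,X)_\nu.$$
Thus $K_{x\nu}=K_{sx,s\nu}$ throughout a non-integral coset of $Q$. The same then holds for $P$ and $R$.

### 5.2. The integral case

Let $a_\lambda\in\mathbb Z$. Let $\Lambda$ be the set of weights $\lambda-\sum n_j\alpha_j$ with the same Casimir eigenvalue as $\lambda$, where $n_i\in\mathbb Z$ and $n_j\in\mathbb N$ for $j\ne i$. Call $\sum_{j\ne i}n_j$ the *depth*. The set $\Lambda$ is $s$-stable and finite in each depth, so all matrix products below are defined.

Define a matrix on $\Lambda$ by
$$C_{xy}=\delta_{sx,y}-v^{-\operatorname{sgn}a_x}\delta_{xy}.$$

**Lemma 5.1.** *We have $KC=GK$ for a matrix $G$ with $\bar G=G$.*

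*Proof.* For a module $X$, write $K_{X,y}=\sum_k\dim H^k(\mathfrak n,X)_y(-v)^k$. If $X$ is $\mathfrak l$-integrable, the Hochschild–Serre spectral sequence gives
$$K_{X,sy}=-vK_{X,y}\ \ (a_y>0),\qquad K_{X,y}=0\ \ (a_y=0).\tag{4}$$
Every row of $KC$ also satisfies (4), and $(KC)_{xy}=K_{x,sy}-v^{-1}K_{xy}$ for $a_y>0$. If $a_x>0$, then $L(x)$ is $\mathfrak l$-integrable, so row $x$ of $KC$ is $-(v+v^{-1})$ times row $x$ of $K$.

Now let $a_x\le0$ and $L=L(x)$. Let $\Gamma^k$ be the derived Zuckerman functors of $\mathfrak l$-finite vectors:
$$\Gamma^kX=H^k(\mathfrak{sl}_2,\mathbb Ch_i;\mathbb C[SL_2]\otimes X).$$
Poincaré duality gives $(\Gamma^kX)^*\cong\Gamma^{2-k}(X^*)$ as $\mathfrak g$-modules [EnW]. The construction and the duality use only that $\mathfrak g$ is locally finite under $\mathfrak l$.

We have $\Gamma^0L=0$, hence $\Gamma^2L=0$. The module $Y=\Gamma^1L$ is self-dual. It is finite-dimensional in each depth, since $L$ has finite length over $\mathfrak l$ in each depth. For $\mathfrak l$-integrable $N$, adjunction gives
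$$\operatorname{Ext}^{k+1}(N,L)=\operatorname{Ext}^k_{(\mathfrak g,\mathfrak l)}(N,Y).\tag{5}$$

For $a_y>0$, take $N=N(y)=M(y)/M(sy)$. The right side of (5) is then $H^k(\mathfrak n,Y)_y$. The composite $M(sy)\to M(y)\to L(y)$ is zero. So by Proposition 4.3(c), the inclusion $M(sy)\to M(y)$ induces zero on $\operatorname{Ext}^\bullet(-,L)$. We obtain
$$0\to H^k(\mathfrak n,L)_{sy}\to H^k(\mathfrak n,Y)_y\to H^{k+1}(\mathfrak n,L)_y\to0.\tag{6}$$
By (4) and (6), row $x$ of $KC$ is $(K_{Y,y})_y$. It remains to show that $Y$ is semisimple, for then we may take $G_{xz}=[Y:L(z)]$.

We claim that every singular vector of $Y$ generates a simple module. By (5), this means that the injection $\operatorname{Ext}^1(L(y),L)\to\operatorname{Ext}^1(N(y),L)$ is onto.

- If $y\ne sx$, the target is $\operatorname{Ext}^1(M(y),L)$ by (6), and Proposition 4.3(c) applies.
- If $y=sx$, the target is one-dimensional. By duality, the source is $\operatorname{Ext}^1(L(x),L(y))$. This surjects onto $H^1(\mathfrak n,L(y))_{sy}=\mathbb C$, so it is nonzero.

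This proves the claim, which also holds for $Y^*\cong Y$.

Let $y$ be maximal among the weights of $Y$ of least depth. Then $Y_y$ generates a submodule $L(y)\otimes Y_y$. The same statement for $Y^*$ gives a quotient $Y\to L(y)\otimes Y_y$ that is bijective in weight $y$. So this submodule is a direct summand. The complement and its dual inherit the claim. Repeating the argument exhausts each depth, so $Y$ is semisimple. ∎

The lemma gives $C=PGK$ and $\bar C=\bar PG\bar K$. Hence $CR=PG\bar K=R\bar C$. The $(\lambda,s\mu)$ entry of this identity is
$$R_{\lambda\mu}=R_{s\lambda,s\mu}+(v^{-\operatorname{sgn}a_\mu}-v^{-\operatorname{sgn}a_\lambda})R_{\lambda,s\mu}.$$
For $a_\lambda>a_\mu$ this is (R3), because $s\nu=\nu$ when $a_\nu=0$. If $\mu\notin\Lambda$, all terms of (R3) vanish.

## 6. Imaginary roots: proof of (R2) and the first part of (R5)

Let $\mu=\lambda-\beta\prec\lambda$ and $n=\operatorname{ht}\beta$. Write $\beta=\sum_{a=1}^n\alpha_{i(a)}$. Then $S_\lambda=T/\mathfrak S$, where $T=(\mathbb C^\times)^n$ and $\mathfrak S$ permutes points of the same colour.

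Let $\mathcal J$ be the intersection complex on $T$ of the pulled-back local system. The stratum $S_\mu$ is the origin. Contraction to it gives
$$\operatorname{Ext}^k(M(\mu),M(\lambda))=H^k_c(S_\lambda,\mathcal I_\lambda)=H_c^k(T,\mathcal J)^{\mathfrak S}.$$

For $J\subset\{1,\dots,n\}$, put $\gamma_J=\sum_{a\in J}\alpha_{i(a)}$. Suppose that the points indexed by $J$ have smaller modulus than all the others. Rotating them once about $0$ has monodromy $q^e$, where
$$e=2\sum_{a<b\text{ in }J}(\alpha_{i(a)},\alpha_{i(b)})-2(\lambda,\gamma_J)=-c_\lambda(\gamma_J).\tag{7}$$

Since $c_\lambda(\beta)=0$, the sheaf $\mathcal J$ is the shifted pullback of a perverse sheaf $\bar{\mathcal J}$ on the torus $\bar T=T/\mathbb C^\times$. The Leray spectral sequence of $T\to\bar T$ is $\mathfrak S$-equivariant, and it degenerates because the bundle is trivial. Therefore
$$\sum_{k,w}\dim\operatorname{gr}^W_w\operatorname{Ext}^k(M(\mu),M(\lambda))\,u^kv^{-w}=(1+uv^{-2})\,V(u,v),\tag{8}$$
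where $V$ is the corresponding polynomial of $H_c^\bullet(\bar T,\bar{\mathcal J})^{\mathfrak S}$. By (2), $R'_{\lambda\mu}(1)=2V(-1,1)$. So the next lemma proves (R2).

**Lemma 6.1.** $V(-1,1)=m(\beta)$.

*Proof.* Deform $\lambda$ and $\mu$ by $t\rho$ over $\mathbb C[[t]]$. The Chevalley complex computing $\operatorname{Ext}^\bullet(M(\mu+t\rho),M(\lambda+t\rho))$ is finite and free. The two Casimir eigenvalues differ by $2t(\rho,\beta)$, so $t$ kills its cohomology.

Let $d_k$ be the dimension of its $k$-th cohomology group. Then $d_0=0$ and $\dim\operatorname{Ext}^k(M(\mu),M(\lambda))=d_k+d_{k+1}$. Hence $V(u,1)=\sum d_{k+1}u^k$.

The Shapovalov map embeds this complex in the acyclic complex for $M^*(\lambda+t\rho)$. So $V(-1,1)$ is the Euler characteristic of the quotient. This is the coefficient of $e^{-\beta}$ in
$$\prod_{\alpha>0}(1-e^{-\alpha})^{\dim\mathfrak g_\alpha}\sum_\gamma\operatorname{ord}_t{\det}_\gamma(\lambda+t\rho)\,e^{-\gamma}.$$
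By [KK], the Shapovalov determinant is, up to a nonzero constant,
$${\det}_\gamma(\lambda)=\prod_{\alpha>0}\prod_{r\ge1}\bigl(2(\lambda+\rho,\alpha)-r(\alpha,\alpha)\bigr)^{\dim\mathfrak g_\alpha\cdot\dim U(\mathfrak n)_{\gamma-r\alpha}}.$$
The coefficient is therefore $\sum_{r\alpha=\beta}\dim\mathfrak g_\alpha=m(\beta)$. ∎

Call $\gamma$ *resonant* if $0<\gamma<\beta$ and $c_\lambda(\gamma)=0$. The key observation is that, for fundamental $\beta$ of negative norm, the resonances lie in an open half-space.

**Lemma 6.2.** *Let $\beta$ be fundamental with $(\beta,\beta)<0$. There is a homomorphism $\theta:Q\to\mathbb Z$ with $\theta(\beta)=0$ and $\theta(\gamma)>0$ for all resonant $\gamma$.*

*Proof.* We use an identity familiar from Kac's work on quiver representations. Write $\beta=\sum b_i\alpha_i$ over its support, and $\gamma=\sum x_ib_i\alpha_i$ with $0\le x_i\le1$. Then
$$(\gamma,\beta-\gamma)=\sum_ix_i(1-x_i)b_i(\alpha_i,\beta)+\sum_{i<j}b_ib_j(\alpha_i,\alpha_j)(x_i-x_j)^2.$$
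Every term is $\le0$. If all vanish, connectedness forces the $x_i$ to be equal, and then $(\beta,\beta)<0$ forces $\gamma\in\{0,\beta\}$.

Put $\theta_0(\gamma)=\operatorname{Re}\,(2(\lambda+\rho)-\beta,\gamma)$. Then $\theta_0(\beta)=0$, and $\theta_0(\gamma)=-(\gamma,\beta-\gamma)>0$ for resonant $\gamma$. Take a nearby rational functional vanishing on $\beta$, and clear denominators. ∎

**Theorem 6.3.** *Let $\beta$ be fundamental with $(\beta,\beta)<0$, and let $c_\lambda(\beta)=0$. Then $\operatorname{Ext}^k(M(\lambda-\beta),M(\lambda))$ has dimension $m(\beta)$ for $k=0,1$, and vanishes for $k\ge2$.*

*Proof.* By (8) and Lemma 6.1, it suffices to show that $H_c^k(\bar T,\bar{\mathcal J})=0$ for $k\ne0$.

*Step 1: gaps.* Consider the proper map
$$\ell:\bar T\to\mathbb R^n/\mathbb R,\qquad t\mapsto(\log|t_a|)_a.$$
Call a nonempty proper subset $J$ a *gap* of $x$ if $g_J=\min_{b\notin J}x_b-\max_{a\in J}x_a$ is positive.

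On the open set where $J$ is a gap, the circle rotating the $J$-coordinates acts freely. It preserves the stratification and the fibres of $\ell$. By (7), the local system has scalar monodromy $q^{-c_\lambda(\gamma_J)}$ along the orbits, and hence so does its intersection complex.

If $\gamma_J$ is not resonant, this scalar is not $1$, so each orbit has zero cohomology. Thus $R\ell_*\bar{\mathcal J}$ vanishes at every $x$ that has a non-resonant gap.

*Step 2: monodromy at infinity.* Define
$$f:\bar T\to\mathbb C^\times,\qquad f(t)=\prod_at_a^{\theta(\alpha_{i(a)})}.$$
Then $\log|f|=-\sum_Jg_J\,\theta(\gamma_J)$, summed over the gaps. If $|f|>1$, some gap has $\theta(\gamma_J)<0$. This gap is non-resonant by Lemma 6.2.

By Step 1, $Rf_!\bar{\mathcal J}$ has zero cohomology on every circle of radius greater than $1$ about $0$. On a large circle its cohomology sheaves are local systems, and the hypercohomology spectral sequence degenerates. So these local systems have no monodromy eigenvalue $1$. Consequently, no perverse cohomology sheaf $\mathcal P^k={}^pH^k(Rf_!\bar{\mathcal J})$ has a constant composition factor.

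A nonconstant simple perverse sheaf on $\mathbb C^\times$ has compactly supported cohomology only in degree $0$. Therefore
$$\dim H^k_c(\bar T,\bar{\mathcal J})=\chi_c(\mathbb C^\times,\mathcal P^k).\tag{9}$$

*Step 3: a generic twist.* Let $\mathcal K$ be a generic rank one local system on $\mathbb C^\times$, and put $\mathcal J'=\bar{\mathcal J}\otimes f^*\mathcal K$. The sheaves $\mathcal P^k\otimes\mathcal K$ again have no constant composition factor, and their Euler characteristics are unchanged. So (9) also computes $\dim H_c^k(\bar T,\mathcal J')$.

For $\mathcal J'$, every gap has nontrivial monodromy, because $\theta(\gamma_J)\ne0$ for resonant $\gamma_J$. By the argument of Step 1, $R\ell_*\mathcal J'$ is supported at the origin. Hence $H_c^\bullet(\bar T,\mathcal J')=H^\bullet(\bar T,\mathcal J')$. Since $\bar T$ is affine, Artin vanishing shows that these groups are concentrated in degree $0$. ∎

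By Proposition 4.3(d), $\operatorname{Ext}^0$ and $\operatorname{Ext}^1$ have weights $\le1$. So (2) gives $R_{\lambda\mu}\in v^{-1}\mathbb Z[v]$, which is the first part of (R5).

## 7. Isotropic roots: the second part of (R5)

Passing to a Levi subalgebra, we may assume that $\mathfrak g$ is affine and $(\lambda+\rho,\delta)=0$. Put $M_j=M(\lambda-j\delta)$ and
$$E=\bigoplus_{k,n}E_n^k,\qquad E^k_n=\operatorname{Ext}^k(M_n,M_0).$$
Tensoring with a one-dimensional module identifies $\operatorname{Ext}^k(M_j,M_i)$ with $E^k_{j-i}$. This makes $E$ an algebra. By Proposition 4.3(d), these identifications preserve weight filtrations.

**Proposition 7.1.** *$E$ is a free graded-commutative algebra on generators of cohomological degrees $0$ and $1$.*

For untwisted $\mathfrak g$ this is the theorem of Frenkel and Teleman [FT]. We recall their argument in a form that covers the twisted case.

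*Proof.* Write $[\mathfrak g,\mathfrak g]=\mathfrak s[z^{\pm1}]^\sigma\oplus\mathbb C\mathbf c$. The PBW filtration on the Chevalley complex of $M_0$ has associated graded $\Lambda\mathfrak n^*\otimes S\mathfrak n^*$. Let $\mathcal H$ be the cohomology of the latter in weights $\mathbb Z\delta$.

By [Sl, Theorem 2.6], $\mathcal H$ is free graded-commutative on generators of degrees $0$ and $1$. Its degree $0$ generators $\varphi$ are the nonzero coefficients of $I(x(z))$, for $x\in\mathfrak n$. Here $I$ runs over basic invariants of $\mathfrak s$ that are $\sigma$-eigenvectors.

The graded complex has two odd derivations that anticommute with the differential. One, $D$, maps $S^1\mathfrak n^*\to\Lambda^1\mathfrak n^*$ by the transpose of $z\partial_z$. The other, $\iota$, maps $\Lambda^1\mathfrak n^*\to S^1\mathfrak n^*$ identically. In weight $-n\delta$ we have $D\iota+\iota D=n$. Passing to indecomposables shows that the $D\varphi$ may be taken as the degree $1$ generators.

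By [FF], each $I$ is the symbol of a central element of the critical vertex algebra of $\mathfrak s$, which may be chosen to be a $\sigma$-eigenvector. Its $\sigma$-twisted modes $S$ lie in the completed enveloping algebra and satisfy
$$[x,S]=(\mathbf c-\mathbf c_{\rm crit})\,\eta_S(x)\qquad(x\in[\mathfrak g,\mathfrak g]).$$
At the critical level, $S$ is a natural endomorphism of every module $X$ in $\mathcal O$, up to a shift by $\mathbb Z\delta$. The cocycle $\eta_S$ likewise defines a functorial self-extension of $X$. Being functorial, these classes graded-commute with all Yoneda classes.

On $M_0$, the symbol of $S$ is the corresponding $\varphi$. By invariance of $I$, the leading term of $[x,S]$ comes only from the central cocycle $\operatorname{Res}(dx,y)$. So the symbol of $\eta_S|_{\mathfrak n}$ is a nonzero multiple of $D\varphi$. The monomials in the $S$ and $\eta_S$ thus give cocycles whose symbols form a basis of $\mathcal H$. They therefore form a basis of $E$. ∎

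Let $\mathfrak m=\bigoplus_{n>0}E_n^0$ and $\bar E=E/\mathfrak mE$. Put $V^0=\mathfrak m/\mathfrak m^2$ and $V^1=\bar E^1$. By Proposition 7.1,
$$\mathfrak m^aE^b/\mathfrak m^{a+1}E^b\cong S^aV^0\otimes\Lambda^bV^1.\tag{10}$$

**Lemma 7.2.** *The isomorphism (10) preserves weight filtrations.*

*Proof.* Fix $N$ and work on $\mathbb A^{N\delta}$. Write $\Delta_j=FM_j$. For $0\le i<j\le l\le N$, composition gives a morphism of mixed Hodge structures
$$\operatorname{Hom}(\Delta_j,\Delta_i[r])\otimes\operatorname{Ext}^k(M_l,M_j)\to\operatorname{Ext}^{k+r}(M_l,M_i).\tag{11}$$
On the image of $F$ it is the Yoneda product. The map $\epsilon$ of Lemma 4.2 is also a morphism of mixed Hodge structures.

For $r=0$, $\epsilon$ is bijective. So the products $E^0_{j-i}\otimes E_{l-j}\to E_{l-i}$ are morphisms of mixed Hodge structures, and the $\mathfrak m^aE$ are substructures.

For $r=1$, Lemma 4.2(b) shows that (11) maps $\ker\epsilon\otimes E_{l-j}$ into $\mathfrak mE$. So the products $E^1_{j-i}\otimes E_{l-j}\to\bar E_{l-i}$ are also morphisms of mixed Hodge structures.

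Iterating, the surjection from $(V^0)^{\otimes a}\otimes(V^1)^{\otimes b}$ onto the left side of (10) is, in degree $N$, a morphism of mixed Hodge structures. The Hodge structure on a factor may depend on its position $(i,j)$, but its weight filtration does not. Strictness of morphisms now proves the lemma. ∎

By (2) and Lemma 7.2, the exponents in (R5) are
$$a_{k,j}=\dim\operatorname{gr}^W_{-j}V^0_k-\dim\operatorname{gr}^W_{-j}V^1_k.$$
Both spaces have weights $\le1$, so $a_{k,j}=0$ for $j<-1$. **This completes the proof of Theorems A and B.** ∎

## 8. Recovering the Kashiwara–Tanisaki formula

**Corollary.** *Suppose that $\lambda$ satisfies conditions 1 and 2 of §1. For $x,y\in W(\lambda)$,*
$$P_{x\circ\lambda,y\circ\lambda}=v^{\ell(y)-\ell(x)}P^{KL}_{x,y}(v^{-2}),$$
*where the length and the Kazhdan–Lusztig polynomials are those of $W(\lambda)$. All other entries in row $x\circ\lambda$ vanish.*

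*Proof.* Every $\nu\in W\circ\lambda$ is non-critical. It is uniquely $x\circ\nu_0$, with $x\in W(\nu)$ and $\nu_0$ satisfying condition 2. Using the $R$-polynomials of [KL], put
$$R^0_{x\circ\nu_0,y\circ\nu_0}=v^{\ell(x)-\ell(y)}R^{KL}_{x,y}(v^2)\qquad(y\in W(\nu)),$$
and set the other entries equal to zero.

Then $R^0$ satisfies (R3). If $\alpha_i$ is integral for $\nu$, this is the recursion of [KL]. Otherwise it holds because conjugation by $s_i$ is an isomorphism of Coxeter systems $W(\nu)\to W(s_i\circ\nu)$ [KT1, §2.2].

Suppose that $0\ne\beta\in Q_+$ and $(\beta,\alpha_i)\le0$ for all $i$. Each connected component $\beta'$ of $\beta$ is an imaginary root [K, Theorem 5.4], so $c_\nu(\beta')\ne0$. By (R1) and (R4), $R_{\nu,\nu-\beta}=0$.

Also $R^0_{\nu,\nu-\beta}=0$. Otherwise a descending chain of reflections would join $\nu$ to $\nu-\beta$. Each step is supported in one component, so this would force $c_\nu(\beta')=0$.

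Induction on height gives $R=R^0$ on these rows. The equation $P=R\bar P$ is then the defining equation of the Kazhdan–Lusztig polynomials. ∎

Setting $v=1$ gives the main theorem of [KT1], without its conditions 3 and 4.

## References

- [AF] T. Arakawa, P. Fiebig, *On the restricted Verma modules at the critical level*, Trans. AMS 364 (2012).
- [BFS] R. Bezrukavnikov, M. Finkelberg, V. Schechtman, *Factorizable sheaves and quantum groups*, Lecture Notes in Math. 1691 (1998).
- [BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. AMS 9 (1996).
- [EK] P. Etingof, D. Kazhdan, *Quantization of Lie bialgebras, VI*, Transform. Groups 13 (2008); arXiv:math/0004042.
- [EnW] T. Enright, N. Wallach, *Notes on homological algebra and representations of Lie algebras*, Duke Math. J. 47 (1980).
- [EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).
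- [FF] B. Feigin, E. Frenkel, *Affine Kac–Moody algebras at the critical level and Gelfand–Dikii algebras*, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).
- [FG] E. Frenkel, D. Gaitsgory, *Localization of $\hat{\mathfrak g}$-modules on the affine Grassmannian*, Ann. of Math. 170 (2009).
- [Fi] P. Fiebig, *The combinatorics of category $\mathcal O$ over symmetrizable Kac–Moody algebras*, Transform. Groups 11 (2006).
- [FT] E. Frenkel, C. Teleman, *Self extensions of Verma modules and differential forms on opers*, Compos. Math. 142 (2006).
- [K] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge, 1990.
- [KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).
- [KL] D. Kazhdan, G. Lusztig, *Representations of Coxeter groups and Hecke algebras*, Invent. Math. 53 (1979).
- [KS1] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, arXiv:1904.09325.
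- [KS2] M. Kapranov, V. Schechtman, *PROBs and perverse sheaves II*, arXiv:2209.02400.
- [KT1] M. Kashiwara, T. Tanisaki, *Kazhdan–Lusztig conjecture for symmetrizable Kac–Moody Lie algebras III*, arXiv:math/9812053.
- [KT2] M. Kashiwara, T. Tanisaki, *Characters of irreducible modules with non-critical highest weights over affine Lie algebras*, in Representations and Quantizations (2000).
- [N] S. Naito, *Kazhdan–Lusztig conjecture for generalized Kac–Moody algebras II*, Trans. AMS 347 (1995).
- [PST] S. Pal, S. Sarkar, G. Krishna Teja, *Characters of modules over negative rank-2 Borcherds–Kac–Moody Lie algebras*, arXiv:2606.20386.
- [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [Sl] W. Slofstra, *Twisted strong Macdonald theorems and adjoint orbits*, arXiv:1105.2971.
- [SW] W. Sawin, I. Whitehead, *Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra*, arXiv:2507.08662.
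- [V] D. Vogan, *Irreducible characters of semisimple Lie groups II*, Duke Math. J. 46 (1979).
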